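\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bG}{\mathbf{G}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
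\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}
\title[Okounkov's dimension conjecture]{Okounkov's dimension conjecture for $q$-analogues of multiple zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the formula conjectured by Okounkov for the Hilbert series of his algebra of $q$-analogues of multiple zeta values, which is also the algebra spanned by the Bradley--Zhao model. Equivalently, we determine the dimension of the space of multiple Eisenstein series in every weight. Our proof regards their generating series as a morphism between cubic curves and reduces it modulo $2$. We also show that the entries $2,3,4,5,6,7,9$ suffice to span, and that the associated Lie algebra has exactly two defining relations for each cusp form.
\end{abstract}

\maketitle

\section{Introduction}

A basic goal in the theory of $q$-analogues of multiple zeta values ($q$MZVs) is to find all of their linear relations. Large families of relations are known, such as Hirose's confluence relations \cite{Hirose}, which are conjectured to be complete. To prove that a family is complete, one also has to bound the dimension from below.

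Okounkov considered the $\Q$-span $\mathsf{qMZV}$ of the series
\[
\sum_{m_1>\cdots>m_d>0}\prod_{j=1}^d\frac{p_j(q^{m_j})}{(1-q^{m_j})^{k_j}}\qquad(d\ge0,\ k_j\ge2,\ p_j\in x\Q[x],\ \deg p_j<k_j),
\]
filtered by the weight $k_1+\cdots+k_d$. As an analogue of Zagier's dimension conjecture, he predicted in \cite[Conjecture 1]{Okounkov} that
\begin{equation}\label{eq:Ok}
\sum_{k\ge0}\dim_\Q(\gr_k\mathsf{qMZV})\,T^k=\frac1{1-T^2-T^3-T^4-T^5+T^8+T^9+T^{10}+T^{11}+T^{12}}.
\end{equation}
Bachmann and K\"uhn \cite{BKnote,BKdim} gave numerical evidence and explained formulas of this shape by conjectural generators and relations governed by modular forms. Hirose, Maesaka and Watanabe \cite{HMW} showed that $\mathsf{qMZV}$ is the span of the Bradley--Zhao $q$MZVs. Bachmann and Kanno \cite{BKan}, building on \cite{BKM}, identified $\gr\mathsf{qMZV}$ with the algebra of multiple Eisenstein series (MESs) introduced in \cite{GKZ}. For formal MESs, a Lie algebra and a coaction were constructed in \cite{BKaw,BB}.

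In this paper, we prove \eqref{eq:Ok}. We also prove that the MESs with entries in $\{2,3,4,5,6,7,9\}$ span all MESs, and we determine the homology of a Lie algebra acting on the actual MESs.

Several of our tools have classical sources. The composition law below extends to arbitrary cubic curves the Ihara--Goncharov law, whose role for MESs was found by Bachmann and Tasaka \cite{BT}. Changing the order on the lattice is the main device of \cite{BKan}. The relations attached to cusp forms are of the kind discovered by Ihara and Takao \cite{Ihara}. Proving independence $2$-adically goes back to Deligne \cite{Deligne} and Brown \cite{Brown}, and characteristic $2$ is central to the recent proof of the Deligne--Drinfeld conjecture \cite{OpenAI,Willwacher}. Dividing a cocycle by the Hasse invariant is borrowed from chromatic homotopy theory \cite{MRW}.

We proceed as follows. Section \ref{sec:idea} states the main theorem and outlines its proof. Section \ref{sec:morph} introduces morphisms between cubic curves, and Section \ref{sec:Lie} constructs the Lie algebra and its relations. In Section \ref{sec:general}, we transport the relations among MESs to a general cubic curve. In Section \ref{sec:mod2}, we deduce the main theorem from the $2$-integrality of the transported relations, which we prove in Section \ref{sec:int}. Section \ref{sec:questions} lists open questions. Appendix \ref{app} contains the proofs of four technical statements.

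\subsection*{Notation}
We write $\Z_{(2)}$ for the ring of rational numbers with odd denominator, and $S_k$ for the space of cusp forms of weight $k$ for $\mathrm{SL}_2(\Z)$. Thus $\sum_k\dim S_k\,T^k=T^{12}/((1-T^4)(1-T^6))$. The weight of $w$ is $|w|$, and $V^\vee$ is the graded dual of $V$.

\section{The basic idea of the proof}\label{sec:idea}

\subsection{The main theorem}
By a \emph{series} over a ring $R$ we mean an element $\Phi\in R\langle\langle b_2,b_3,\dots\rangle\rangle$ with constant term $1$. The coefficient of $b_{k_1}\cdots b_{k_d}$ is denoted by $z_{k_1,\dots,k_d}(\Phi)$. We call the function $z_{k_1,\dots,k_d}$ a \emph{word} of weight $k_1+\cdots+k_d$ and depth $d$.

For a real basis $(\omega,\nu)$ of $\C$, order the points $m\omega+n\nu$ lexicographically in $(m,n)\in\Z^2$, and define the series $\bG(\omega,\nu)$ by
\[
z_{k_1,\dots,k_d}(\bG(\omega,\nu))\coloneqq\sum_{\lambda_1\succ\cdots\succ\lambda_d\succ0}\lambda_1^{-k_1}\cdots\lambda_d^{-k_d},
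\]
where the sums over $n$ are taken first. The MES $G_{k_1,\dots,k_d}(\tau)$ is the case $(\omega,\nu)=(\tau,1)$ with $\operatorname{Im}\tau>0$. Let $\cE$ be the $\Q$-algebra spanned by the MESs, and $\cE^{\mathrm{adm}}$ the span of $1$ and the MESs with $k_1\ge3$. Put $\cM\coloneqq\Q[G_4,G_6]$ and $\cQ\coloneqq\cM[G_2]$.

\begin{thm}[{\cite{BKan}}]\label{thm:BK}
The algebra $\cE$ is graded by weight and is isomorphic to $\gr\mathsf{qMZV}$, and $\cE\otimes\C$ embeds into the holomorphic functions of $\tau$. It is the polynomial ring $\cE^{\mathrm{adm}}[G_2]$, and $D\coloneqq\partial/\partial G_2$ sends $G_{2,k_2,\dots,k_d}$ to $G_{k_2,\dots,k_d}$. The derivation $\theta\coloneqq2\pi i\,d/d\tau$ preserves $\cE$, and $[D,\theta]$ acts on $\cE_k$ as $-2k$.
\end{thm}

Put $\mathsf K\coloneqq\{2,3,4,5,6,7,9\}$. Our result is the following.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item The Hilbert series of $\cE\simeq\gr\mathsf{qMZV}$ is given by \eqref{eq:Ok}.
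\item Every MES is a $\Z_{(2)}$-linear combination of MESs whose entries lie in $\mathsf K$.
\item The Lie algebra $\fe$ of Section \ref{sec:Lie} has one generator in weight $2$, one generator in each odd weight $\ge3$, and exactly $2\dim S_k$ defining relations in weight $k$. Its homology vanishes in degrees $\ge3$.
\end{enumerate}
\end{thm}

Let $\mathfrak H$ be the free $\Z_{(2)}$-module on the words, and $I$ the kernel of $\mathfrak H\to\cE$. We fix a graded complement $H$ of $I$ and a homogeneous basis $\mathcal B\ni1$ of $H$. We identify $H$ with the subring $\mathfrak H/I$ of $\cE$. The points of $X\coloneqq\operatorname{Spec}\cE$ are series, and the $\bG(\tau,1)$ are Zariski dense in $X$.

\subsection{Outline}
A point $\Phi$ of $X$ defines a morphism, in a sense to be explained, from the cuspidal cubic $y^2=x^3$ to
\begin{equation}\label{eq:target}
y^2=x^3-30z_4(\Phi)x-70z_6(\Phi).
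\end{equation}
Modulo $2$ the source and the target coincide, so points of $X$ can be composed. If the reduction of $X$ is closed under composition, then $(H/2H)^\vee$ is an algebra. We find in this algebra seven elements, of weights in $\mathsf K$, whose leading terms generate an algebra with Hilbert series \eqref{eq:Ok}. This gives the lower bound. The upper bound comes from the relations attached to cusp forms.

Closure under composition follows once every relation in $I$ deforms to a general cubic curve without acquiring an even denominator. For example, the relation $G_6+3G_{4,2}-6G_{3,3}=0$ deforms on $y^2+xy=x^3$ to
\[
z_6+3z_{4,2}-6z_{3,3}=z_{2,2}-3z_{2,3}-3z_{3,2}.
\]
The first even denominator would produce a cocycle modulo $2$. At the supersingular curve such a cocycle has to be $z_2$ or $z_2^2$, and we exclude both by twisting $q$-expansions modulo $7$.

\section{Morphisms between cubic curves}\label{sec:morph}

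\subsection{Definition of morphisms}
Let $C$ be a possibly singular cubic
\[
y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6
\]
over $R$. We give $a_i$ weight $i$, and write $\Z[a]$ for $\Z[a_1,a_2,a_3,a_4,a_6]$. Let $u\coloneqq-x/y$ be the parameter of the formal group. The ring $R[C]=R[x,y]\subset R((u))$ has the basis $1,e_2,e_3,\dots$, where $e_{2i}\coloneqq x^i$ and $e_{2i+3}\coloneqq-x^iy$, so that $e_k=u^{-k}+\cdots$. A \emph{coordinate change} is a substitution $(x,y)\mapsto(x+r,y+sx+t)$.

For a variable nilpotent associative $R$-algebra $\fm$, put
\[
\Gr_C\coloneqq(1+\fm\otimes R[C])/(1+\fm)\ \subset\ (1+\fm((u)))/(1+\fm[[u]]).
\]
A class $A\in\Gr_C$ has a unique representative $1+\sum A_ke_k$. For a series $\Phi$, let $\Phi(A)\in1+\fm$ be its value at $b_k=A_k$. Let $\Phi_1$ be the linear form on $R[C]$ with $1\mapsto0$ and $e_k\mapsto z_k(\Phi)$. For a point $P$ of the formal group, the translate $\tau_PA\colon P'\mapsto A(P+P')$ is a power series in $u(P)$ whose coefficients are regular in $P'$ away from the origin. We may therefore define
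\begin{align*}
(\Phi\cdot A)(P)&\coloneqq\Phi(\tau_PA)A(P),\\
(\tr_\Phi f)(P)&\coloneqq f(P)+\Phi_1\bigl(P'\mapsto f(P+P')+f(P-P')\bigr)\qquad(f\in R[C]).
\end{align*}

\begin{defn}
A \emph{morphism} $C\to C'$ consists of a series $\Phi$ and an identification of the two formal groups with $u'=u+O(u^2)$, such that
\begin{itemize}
\item[(M1)] $\Phi(AB)=\Phi(A)\Phi(B)$ whenever the coefficients of $A$ commute with those of $B$;
\item[(M2)] $\Phi\cdot\Gr_C\subset\Gr_{C'}$ and $\tr_\Phi R[C]\subset R[C']$.
\end{itemize}
It is \emph{normalized} if $x'-x$ and $y'-y$ vanish at the origin. The composite with a series $\Psi$ on $C'$ is
\[
(\Psi\circ\Phi)(A)\coloneqq\Psi(\Phi\cdot A)\,\Phi(A).
\]
\end{defn}

A morphism becomes normalized after a unique coordinate change of its target. Unless we say otherwise, morphisms are normalized.

\begin{lem}\label{lem:groupoid}
The morphisms form a groupoid, with the following properties.
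\begin{enumerate}
\item With $\beta_2=a_1^2+4a_2$ and $\beta_4=2a_4+a_1a_3$, the target of $\Phi$ has $a_i'=a_i$ for $i\le3$ and
\begin{equation}\label{eq:Velu}
a_4'=a_4-30z_4-5\beta_2z_2,\qquad a_6'=a_6-70z_6-20\beta_2z_4-(\beta_2^2+21\beta_4)z_2.
\end{equation}
\item On morphisms, a product of words agrees with a homogeneous $\Z[a]$-linear combination of words. So does each coefficient of $\Phi^{-1}$.
\item For each word $w$ there are homogeneous $\Z[a]$-linear combinations of words $w^v$, of weight $|w|-|v|$, such that
\begin{equation}\label{eq:coprod}
w(\Psi\circ\Phi)=w(\Psi)+w(\Phi)+\sum_{0<|v|<|w|}w^v(\Phi)\,v(\Psi)\qquad(w\ne1).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The map $A\mapsto\Phi\cdot A$ commutes with translations and with the products in (M1). Hence $(\Psi\circ\Phi)\cdot A=\Psi\cdot(\Phi\cdot A)$, composition is associative, and it preserves (M1). Taking $\fm^2=0$ gives
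\begin{equation}\label{eq:depth1}
(\Psi\circ\Phi)_1(f)=\Psi_1(\tr_\Phi f)+\Phi_1(f),
\end{equation}
and so $\tr_{\Psi\circ\Phi}=\tr_\Psi\tr_\Phi$.

Up to constants, $x'=\tr_\Phi x$ and $y'=\tr_\Phi y$. Thus the expansions of $x',y',u'$ are integral polynomials in $a$ and the $z_k$. The $a_i'$ are found by comparing the terms of order $\le0$ in the Weierstrass equation. These terms are linear in $\Phi_1$. We therefore obtain V\'elu's formulas \cite{Velu} with the sum over half of the kernel replaced by $\Phi_1$, and this is (1).

The representative of $\Phi\cdot A$ in $\Gr_{C'}$ is computed modulo successive powers of $\fm$ by matching polar parts with the $e_k'$. This is homogeneous and involves no division. It is thus an integral substitution $b_k\mapsto b_k+(\text{higher weight})$, which has an integral inverse. The formula $\Phi^{-1}(\Phi\cdot A)\coloneqq\Phi(A)^{-1}$ defines the inverse morphism. Finally, (M1) for generic $A$ and $B$ expresses products of words linearly. This proves (2) and (3).
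\end{proof}

For a morphism $\Phi$, put $(\iota\Phi)(A)\coloneqq\Phi(P\mapsto A(-P))$. Then $\iota\Phi$ is a morphism with the same target, and $\iota(\Psi\circ\Phi)=\iota\Psi\circ\iota\Phi$. Both $\iota$ and the coordinate changes act on words by integral homogeneous formulas. Modulo words of smaller weight, they send $w$ to $(-1)^{|w|}w$ and to $w$, respectively.

\subsection{MESs as morphisms}\label{sub:MES}
Let $C_0$ be the curve $y^2=x^3$. Here $u$ is an additive coordinate and $e_k=u^{-k}$. In the following products, factors with larger index stand on the left. Put
\[
Z_\nu(A)\coloneqq\prod_{n>0}A(n\nu).
\]
The class $Z_\nu\cdot A$ is represented by $B(u)=\prod_{n\in\Z}A(u+n\nu)$. This function is periodic and tends to $1$ at both ends of $\C/\Z\nu$. So $Z_\nu$ is a morphism from $C_0$ to the nodal cubic with smooth locus $\C/\Z\nu$. On that cubic put $\Pi_\omega(B)\coloneqq\prod_{m>0}B(m\omega)$, where $B$ is normalized to be $1$ at the node. Since $\prod_{m\in\Z}B(u+m\omega)$ is elliptic, $\Pi_\omega$ is a morphism to $\C/(\Z\omega+\Z\nu)$. Summing row by row, we get
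\begin{equation}\label{eq:rows}
\bG(\omega,\nu)=\Pi_\omega\circ Z_\nu,\qquad\bG(\omega,-\nu)=\Pi_\omega\circ Z_{-\nu}.
\end{equation}
By density, every point of $X$ is a morphism from $C_0$ to \eqref{eq:target}.

For $\nu=2\pi i$, the nodal cubic has the model $y^2+xy=x^3$, with $x=e^u/(1-e^u)^2$ and $y=e^{2u}/(1-e^u)^3$. In this model $\Pi_{2\pi i\tau}$ has coefficients in $\Z[[q]]$, where $q=e^{2\pi i\tau}$, and its target is the Tate curve.

\section{The Lie algebra of MESs}\label{sec:Lie}

\subsection{Generators}
Let $E$ be the group of morphisms $g\colon C_0\to C_0$ with $X\circ g=X$. It is a graded pro-unipotent group over $\Q$, and $E\subset X$ since $1\in X$. Let $\fe$ be its graded Lie algebra. We have $\Phi\circ e^{tb_2}=e^{tb_2}\Phi$. By Theorem \ref{thm:BK}, it follows that $e^{tb_2}\in E$, and its generator acts on $\cE$ as $D$. We denote this generator by $D$ too.

Since $X$ is graded and defined over $\Q$, it contains $\bG(\omega,\nu)$ for bases of either orientation. Hence $\rho_\nu\coloneqq Z_\nu^{-1}\circ Z_{-\nu}$ lies in $E(\C)$ by \eqref{eq:rows}. From $\rho_{-\nu}=\rho_\nu^{-1}$ and \eqref{eq:depth1} we get
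\[
\rho_\nu=\exp\sum_{k\ge3\text{ odd}}\nu^{-k}\sigma_k,\qquad\sigma_k\in\fe_k\otimes\C,\qquad\sigma_kG_l=-2\zeta(k)\delta_{kl}.
\]

Order the primitive vectors of $\Z\tau+\Z$ by their arguments in $[0,2\pi)$. Complete each of them to a basis $(\omega,\nu)$ with $\operatorname{Im}(\omega/\nu)>0$, and put $\bG_\nu^\pm\coloneqq\bG(\omega,\pm\nu)$. Thus $\bG_\nu^-=\bG_\nu^+\circ\rho_\nu$.

\begin{lem}\label{lem:jump}
Let $F\in\cE^{\mathrm{adm}}$ and $j_\nu\coloneqq F(\bG_\nu^-)-F(\bG_\nu^+)$. Then $j_\nu=O(|\nu|^{-5/2})$, and
\[
F(\bG_\nu^+)=F(\bG_1^+)+\sum_{\mu<\nu}j_\mu,\qquad\sum_\mu j_\mu=0.
\]
\end{lem}

The proof is in Appendix \ref{app:jump}.

\begin{prop}\label{prop:torsor}
We have $\cE^E=\cM$ and $\cE\simeq\cM\otimes(\mathrm U\fe)^\vee$ as graded $\cM$-modules. The Lie algebra $\fe\otimes\C$ is minimally generated by $D,\sigma_3,\sigma_5,\dots$.
\end{prop}

\begin{proof}
Let $E_1\subset E_\C$ be the subgroup generated by $D$ and the $\sigma_k$. A homogeneous $E_1$-invariant $F$ lies in $\cE^{\mathrm{adm}}\otimes\C$ and has $j_\nu=0$ for all $\nu$. By Lemma \ref{lem:jump}, $F(\bG^+_\nu)$ does not depend on $\nu$. As $F$ is bounded at the cusp, it is a modular form. Conversely $\cM$ is $E$-invariant by \eqref{eq:target}. So both groups have the same invariants.

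Restriction to either group is a surjection of connected graded comodule algebras. By \cite[Theorem 4.7]{MM}, $\cE$ is the tensor product of the invariants and the coordinate ring of that group. Comparing Hilbert series gives $E_1=E_\C$. The generators are minimal because they are detected by the additive characters $z_2,z_3,z_5,\dots$.
\end{proof}

Let $E'\subset E$ be the kernel of $z_2$. Let $\cP\subset\cE$ be the span of $\cQ$ and the $\theta^iG_k$ with $i\ge0$ and $k\ge3$ odd. The vector field $\theta$ on $X$ is defined over $\Q$. By complex conjugation, it therefore acts as $2\pi i\,d/d\tau$ along $\bG(\tau,-1)$ as well as along $\bG(\tau,1)$. Hence $\theta$ commutes with $\rho_1$, and so with each $\sigma_k$. Using Theorem \ref{thm:BK}, we conclude that
\begin{equation}\label{eq:pairing}
\sigma_kD^j(\theta^iG_l)\text{ is a constant, and it is nonzero exactly when }(i,l)=(j,k).
\end{equation}
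In particular $\cP/\cQ$ has Hilbert series $T^3/(1-T^2)^2$, and $E'$ changes each element of $\cP$ only by a constant.

\subsection{Relations}
The following symmetry is proved in Appendix \ref{app:eps}.

\begin{lem}\label{lem:eps}
There is an automorphism of $\fe\otimes\C$ with $D\mapsto-D$ and $\sigma_k\mapsto\sigma_k$.
\end{lem}

\begin{prop}\label{prop:H2}
The weight $k$ part of $H_2(\fe)$ has dimension at least $2\dim S_k$.
\end{prop}

\begin{proof}
Let $\mathfrak f$ be the free Lie algebra on $D$ and the $\sigma_k$, and let $\mathfrak r$ be the kernel of $\mathfrak f\to\fe\otimes\C$. Then $H_2(\fe)\otimes\C=\mathfrak r/[\mathfrak f,\mathfrak r]$.

Put $\eta_\nu\coloneqq z_2(\bG_\nu^\pm)$. The transformation law of $G_2$ gives $\eta_\mu-\eta_\nu=\pm\pi i\det(\nu,\mu)/(\nu\mu)$ with a fixed sign, so $\eta_\nu$ is bounded. Lemma \ref{lem:jump} applies to every coefficient of $\hat\bG_\nu^\pm\coloneqq\bG_\nu^\pm\circ e^{-\eta_\nu D}$, and
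\[
\hat\bG_\nu^-=\hat\bG_\nu^+\circ\exp\sigma(\nu),\qquad\sigma(\nu)\coloneqq\sum_k\nu^{-k}e^{\eta_\nu\ad D}\sigma_k.
\]
Composition on the right is linear and unipotent. Iterating Lemma \ref{lem:jump} therefore shows that the absolutely convergent product $\prod_\nu\exp\sigma(\nu)$, taken in increasing order, is $1$ in $E$. Thus the weight $k$ part $r_k(\tau)$ of its logarithm, computed in $\mathfrak f$, lies in $\mathfrak r$. Since $\sigma(-\nu)=-\sigma(\nu)$, the part of the logarithm that is quadratic in the $\sigma$'s equals
\[
\tfrac18\sum_{\nu,\mu}\sgn\det(\nu,\mu)\,[\sigma(\nu),\sigma(\mu)].
\]

By \eqref{eq:pairing}, no element of $\mathfrak r$ has a term linear in the $\sigma$'s. So taking the quadratic part modulo the image of $\ad D$ is well defined on $\mathfrak r/[\mathfrak f,\mathfrak r]$. In degrees $0$ and $1$ in $D$, the target has the bases $[\sigma_a,\sigma_b]$ $(a<b)$ and $[\sigma_a,[D,\sigma_b]]$ $(a\le b)$. For $n=0,1$, the coordinates of $r_k(\tau)$ in degree $n$ are nonzero multiples of
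\[
E^n_{a,b}(\tau)\coloneqq\sum_{\det(\nu,\mu)>0}\frac{\det(\nu,\mu)^n}{\nu^{a+n}\mu^{b+n}}\qquad(a,b\ge3\text{ odd},\ a+b+2n=k).
\]
By \cite[\S2.2]{DO}, this is a cusp form, and its Petersson product with a normalized eigenform $f$ is $L(f,n+1)L(f,a+n)$ times a nonzero constant independent of $f$. Here $L(f,n+1)\ne0$, by the functional equation and the Euler product.

We claim that the $E^n_{a,b}$ span $S_k$ for each $n$. It suffices to show that a cusp form $f$ with all $L(f,a+n)=0$ vanishes. For $n=0$, its even period polynomial is a multiple of $x^{k-2}-1$. For $n=1$, its odd period polynomial is a multiple of $x^{k-3}+x$, and hence is zero, because odd period polynomials vanish at $1$. In both cases $f=0$ by the Eichler--Shimura theorem \cite[\S1.1]{KZ}.

By Lemma \ref{lem:eps}, the parts of $r_k(\tau)$ of even and of odd degree in $D$ lie in $\mathfrak r$ separately. As $\tau$ varies, they give $2\dim S_k$ independent classes.
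\end{proof}

\section{Relations over a general cubic curve}\label{sec:general}

\subsection{Deformation of the relations}
By Proposition \ref{prop:torsor}, every cubic $C$ over $\C$ is the target of some $\Phi\in X$ up to a coordinate change $(r,s,t)$. Put $X_C\coloneqq X\circ\Phi^{-1}$. The linear relations among words on $X_C$ are the functions $\Psi\mapsto i(\Psi\circ\Phi)$ with $i\in I\otimes\C$. By \eqref{eq:coprod}, $\mathcal B$ is a basis of the functions on $X_C$, and each $i\in I_k$ agrees on $X_C$ with a unique combination $\kappa(i)$ of elements of $\mathcal B$ of weight less than $k$.

The coefficients of $\kappa(i)$ are homogeneous polynomials in $\Phi,r,s,t$ over $\Q$. They are $E$-invariant, so they lie in $\cM[r,s,t]=\Q[a]$. Consequently $X_C$ depends only on $C$, and two choices of $\Phi$ differ by an element of $E$. The family $(X_C)$ is stable under composition, under $\iota$, and under coordinate changes.

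Put $\cO\coloneqq H\otimes\Z_{(2)}[a]$ and $\cO_{\le n}\coloneqq H_{\le n}\otimes\Z_{(2)}[a]$. We regard their elements as functions of $C$ and $\Psi\in X_C$. The \emph{filtration} of an element is the largest $n$ for which its component in $H_n\otimes\Z_{(2)}[a]$ is nonzero, and this component is its \emph{top term}. For $F\in\cO\otimes\Q$, define $F_v\in\cO\otimes\Q$ by
\[
F(\Psi'\circ\Psi)=\sum_{v\in\mathcal B}F_v(\Psi)\,v(\Psi').
\]

\begin{defn}
We denote by $(\mathrm{Int}_k)$ the assertion that $\kappa(i)\in\cO$ for all $i\in I$ of weight at most $k$.
\end{defn}

If $(\mathrm{Int}_k)$ holds and $n\le k$, then $\cO_{\le n}$ contains all words of weight at most $n$ and is stable under $\iota$ and coordinate changes. Moreover $F_v\in\cO_{\le n-|v|}$ for $F\in\cO_{\le n}$.

\subsection{Functions of depth one}
For $F\in\cP$, choose $\Phi$ as above with $z_2(\Phi)=0$, and put
\[
\tilde F(\Psi)\coloneqq F(\Psi\circ\Phi)-F(\Phi).
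\]
Since $E'$ changes $F$ only by a constant, this is independent of $\Phi$. So $\tilde F$ is an element of $\cO\otimes\Q$, with top term $F$ if $F$ is homogeneous of positive weight. Let $\tilde\cP$ and $\tilde\cQ$ be the $\Q[a]$-modules spanned by $1$ and the $\tilde F$ with $F\in\cP$ and $F\in\cQ$, respectively. Then $\tilde\cQ$ is a ring. By \eqref{eq:depth1} it contains all $z_{2i}$, and $z_2=\tilde G_2$.

For an arbitrary $\Phi\in X$ with target $C$, we have
\begin{equation}\label{eq:tilde}
\tilde F(\Psi)=\sum_{n\ge0}\frac{(-z_2(\Phi))^n}{n!}\bigl((D^nF)(\Psi\circ\Phi)-(D^nF)(\Phi)\bigr).
\end{equation}
In the same way, $\tilde F(\Psi'\circ\Psi)-\tilde F(\Psi)=\sum_nz_2(\Psi)^n\,\widetilde{D^nF}(\Psi')/n!$. Replacing $\Phi$ by $\iota\Phi$ shows that $\iota\tilde F=(-1)^{|F|}\tilde F$. In view of \eqref{eq:Velu}, we obtain
\begin{equation}\label{eq:Peq}
p_v\in\tilde\cQ\quad(v\ne1),\qquad\iota p+p\in\tilde\cQ\qquad\text{for all }p\in\tilde\cP.
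\end{equation}

\subsection{Twisting modulo $7$}\label{sub:twist}
We identify $F\in\cP$ with its value at $\bG(2\pi i\tau,2\pi i)$, which lies in $\Q[[q]]$. Write $F=F^++F^-$ according to the parity of the weight. Then
\[
F^+=\sum_{N\ge0}\alpha_Nq^N,\qquad F^-=\text{const}+\sum_{m,n>0}f(m,n)q^{mn}
\]
for a symmetric polynomial $f$. For $\theta^iG_k$ it is a multiple of $(mn)^i(m^{k-1}+n^{k-1})$. Let $\chi$ be the quadratic character modulo $7$, so that $\chi(-1)=-1$ and $\chi(2)=1$. Define
\[
F^\chi\coloneqq\sum_{\chi(N)=1}\alpha_Nq^N+\sum_{\chi(mn)=1}\chi(n)f(m,n)q^{mn}.
\]
The first sum is a combination of the translates $F^+(\tau+j/7)$. For odd $k$, the series $G_k^\chi$ is a combination of such translates of the Eisenstein series of weight $k$ and character $\chi$. Also $F\mapsto F^\chi$ commutes with $\theta$. Hence $F^\chi$ is a quasimodular form for $\Gamma_1(49)$ of the same weight as $F$, and $(DF)^\chi=\partial F^\chi/\partial G_2$.

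Call a number \emph{integral} if it lies in $\Z_{(2)}[\zeta_3]$. The next lemma is proved in Appendix \ref{app:twist}.

\begin{lem}\label{lem:twist}
Let $F\in\cP\otimes\Q(\zeta_3)$. If the nonconstant coefficients of $F^++F^-$ and $F^+-F^-$ are integral, then $F^\chi$ has integral coefficients.
\end{lem}

Let $\cR$ be the graded ring of modular forms for $\Gamma_1(147)$ with integral $q$-expansion. Moving the point $\zeta_3$ to $(0,0)$ and making its tangent horizontal puts the Tate curve into the form
\begin{equation}\label{eq:level3}
y^2+a_1xy+a_3y=x^3.
\end{equation}
This coordinate change is defined over $\Z_{(2)}[\zeta_3][[q]]$, and it embeds $R_3\coloneqq\Z_{(2)}[a_1,a_3]$ into $\cR$. Modulo $2$, the form $a_1$ is the Hasse invariant, and $a_3$ has no supersingular zero. Restrict $\tilde\cP$ to the family \eqref{eq:level3}, and define a $\Q[a_1,a_3]$-linear map $\Theta\colon\tilde\cP\to\cR\otimes\Q$ by
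\[
\Theta(1)\coloneqq0,\qquad\Theta(\tilde F)\coloneqq\sum_{n\ge0}\frac{(-G_2)^n}{n!}(D^nF)^\chi.
\]
The right-hand side is modular because $\partial/\partial G_2$ kills it.

\begin{prop}\label{prop:Theta}
If $p\in\tilde\cP$ agrees as a function with an $R_3$-linear combination of words of arbitrary weights, then $\Theta(p)\in\cR$.
\end{prop}

\begin{proof}
We may assume that $p$ is homogeneous. Consider the point
\[
\Psi\coloneqq\bG(2\pi i\tau',2\pi i)\circ\bG(2\pi i\tau,2\pi i)^{-1}=\Pi_{2\pi i\tau'}\circ\Pi_{2\pi i\tau}^{-1}
\]
of $X_C$, where $C$ is the Tate curve in the form \eqref{eq:level3}. By Lemma \ref{lem:groupoid} and Section \ref{sub:MES}, both $p(\Psi)$ and $p(\iota\Psi)$ are integral power series in $q$ and $q'=e^{2\pi i\tau'}$. By \eqref{eq:tilde}, there are $F_N\in\cP\otimes\Q(\zeta_3)$ such that, up to terms independent of $q'$,
\[
p(\Psi)=\sum_Nq^N(F_N^++F_N^-)(q'),\qquad p(\iota\Psi)=\sum_Nq^N(F_N^+-F_N^-)(q'),
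\]
and $\Theta(p)=\sum_Nq^NF_N^\chi(q)$. Now apply Lemma \ref{lem:twist}.
\end{proof}

\begin{lem}\label{lem:detect}
Modulo $2$, neither $\Theta(z_2)$ nor $\Theta(z_2^2)$ vanishes at all supersingular points.
\end{lem}

\begin{proof}
Let $g\coloneqq\sum_{m,n>0}nq^{mn}$. Then $\Theta(z_2)=g^\chi$, and $\Theta(z_2^2)=(g^2)^\chi-2gg^\chi\equiv(g^\chi)^2$ because $\chi(2)=1$. So it suffices to treat $g^\chi$. The coefficients of $q^N$ and $q^{2N}$ in $g^\chi$ have the same parity, whence
\begin{equation}\label{eq:AS}
q\frac{d}{dq}g^\chi\equiv g^\chi+(g^\chi)^2\pmod2.
\end{equation}
The Hasse invariant has simple zeros. If $g^\chi$ vanished at all of them, it would be congruent to a nonconstant form of weight $1$ in characteristic $2$. By Katz's theorem \cite{Katz}, $q\,d/dq$ raises a minimal weight prime to $p$ by exactly $p+1$. The left side of \eqref{eq:AS} would then have minimal weight $4$, while the right side occurs in weight $2$. This is a contradiction.
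\end{proof}

\section{Reduction modulo $2$}\label{sec:mod2}

\subsection{A quadratic algebra}
Put $c_n\coloneqq b_{n+1}$ and $\cW\coloneqq\F_2\langle c_1,c_2,\dots\rangle$. For $n+1\in\mathsf K$, define a derivation $\partial_n$ and an operator $\xi_n$ of weight $n+1$ on $\cW$ by
\[
\partial_nc_l\coloneqq\sum_{0<i<n}\binom ni[c_i,c_{l+n-i}],\qquad\xi_n\psi\coloneqq c_n\psi+\partial_n\psi.
\]
Let $\cU$ be the algebra generated by the seven operators $\xi_1,\dots,\xi_6,\xi_8$.

\begin{prop}\label{prop:U}
The algebra $\cU$ has the eight defining relations
\begin{gather*}
[\xi_3,\xi_1]=0,\qquad[\xi_6,\xi_2]=0,\qquad[\xi_3,\xi_4]=[\xi_5,\xi_2]=[\xi_6,\xi_1],\\
[\xi_3,\xi_2]=[\xi_1,\xi_4],\quad[\xi_5,\xi_1]=[\xi_2,\xi_4],\quad[\xi_5,\xi_4]=[\xi_1,\xi_8],\quad[\xi_6,\xi_4]=[\xi_2,\xi_8].
\end{gather*}
It has global dimension $2$ and Hilbert series \eqref{eq:Ok}. The map $\cU\to\cW$, $\xi\mapsto\xi\cdot1$, is injective, and it stays injective after setting $b_k=0$ for $k\notin\mathsf K$.
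\end{prop}

We prove this in Appendix \ref{app:U}. For $m=1,3$, let $\mathsf s_m$ be the derivation $c_n\mapsto nc_{n+m}$ of $\cW$. One checks on the letters that $[\mathsf s_m,\xi_n]$ is $\xi_{n+m}$ for odd $n$ and $0$ for even $n$. So $\mathsf s_m$ acts on $\cU$ as a derivation.

Put $h\coloneqq[\xi_3,\xi_5]$, and let $J$ be the ideal generated by $\xi_2,\xi_4,\xi_6,\xi_8$ and $h$. Then $\cU/J=\F_2[\xi_1,\xi_3,\xi_5]$ has the Hilbert series of $\cQ$. Let $L_n$ be the span of the elements $\xi_3^i\xi_5^lh$ of weight $n$, and let $\mu_n$ be the number of such pairs $(i,l)$. Thus $\mu_n=0$ unless $n\ge10$ is even.

\begin{lem}\label{lem:count}
Let $V\coloneqq\cU/J\cU_+$, where $\cU_+$ is the part of positive weight.
\begin{enumerate}
\item For even $n$, we have $\dim V_n/L_n\le\dim\cP_n$.
\item For odd $n$, we have $\dim V_n/\mathsf s_3L_{n-3}\le\dim\cP_n-\mu_{n-3}$ and
\[
\dim V_n/(\mathsf s_3L_{n-3}+\mathsf s_1L_{n-1})\le\dim\cP_n-\mu_{n-3}-\mu_{n-1}.
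\]
\end{enumerate}
\end{lem}

\begin{proof}
The left $\F_2[\xi_1,\xi_3,\xi_5]$-module $J/J\cU_+$ is generated by $\xi_2,\xi_4,\xi_6,\xi_8,h$. In it $\xi_1h=[\xi_3,[\xi_2,\xi_4]]=0$, which gives (1). Its part of odd weight is a quotient of the module $V'$ with generators $\xi_2,\xi_4,\xi_6,\xi_8$ and relations
\[
\xi_3\xi_2=\xi_1\xi_4,\qquad\xi_3\xi_4=\xi_5\xi_2=\xi_1\xi_6,\qquad\xi_5\xi_4=\xi_1\xi_8.
\]
The determinant of these relations is $\xi_1^2(\xi_3^2+\xi_1\xi_5)\ne0$. Hence $V'$ has Hilbert series
\[
\frac{T^3+T^5-T^9-T^{11}}{(1-T^2)(1-T^4)(1-T^6)}=\frac{T^3}{(1-T^2)^2},
\]
which is that of $\cP/\cQ$. Since $\mathsf s_m\cU\subset J$, the maps $\mathsf s_m$ are module endomorphisms of $J/J\cU_+$, and
\[
\mathsf s_1h=\xi_5\xi_4+\xi_3\xi_6,\qquad\mathsf s_3h=\xi_5\xi_6+\xi_3\xi_8.
\]
These two elements of $V'$ are independent over $\F_2[\xi_3,\xi_5]$, as we see by setting $\xi_1=\xi_2=\xi_4=0$. This gives (2).
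\end{proof}

\subsection{The dual of $H/2H$}
Let $\Lambda\subset\cW$ be the annihilator of $I$, so that $\Lambda=(H/2H)^\vee$. Let $\gr\Lambda\subset\cW$ be the span of the terms of lowest depth of the elements of $\Lambda$. For $\phi,\psi\in\Lambda$ of positive weight, define $\phi\star\psi\in\cW$ through \eqref{eq:coprod} by
\[
\langle w,\phi\star\psi\rangle\coloneqq\sum_v\langle w^v|_{a=0},\phi\rangle\langle v,\psi\rangle,
\]
and let $1$ be the unit.

\begin{prop}\label{prop:Lambda}
Assume $(\mathrm{Int}_k)$. Then the following hold in weights at most $k$.
\begin{enumerate}
\item $\Lambda$ is an algebra under $\star$, and $\gr\Lambda=\cU\cdot1\simeq\cU$ as algebras.
\item The coordinate changes $y\mapsto y+sx$ and $y\mapsto y+t$ induce, to first order, operators on $\Lambda$ which act on $\gr\Lambda$ as $\mathsf s_1$ and $\mathsf s_3$.
\item Theorem \ref{thm:main} holds.
\end{enumerate}
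\end{prop}

\begin{proof}
\emph{Closure.} Let $\Phi$ be the universal point of $X$, with coefficients in $H$. Its target $C'$ is \eqref{eq:target}, so $a_i'\in2H$. Every coefficient of $\kappa$ is a polynomial in $a$ without constant term. By $(\mathrm{Int}_k)$, these coefficients therefore lie in $2H$ at $C'$. Now expand the identity $i(\Psi\circ\Phi)=0$, for $i\in I$ and $\Psi\in X_{C'}$, in the basis $\mathcal B$. Modulo $2$ we get $\sum_vi^v\otimes v=0$ in $H/2H\otimes H/2H$. Hence $\Lambda$ is closed under $\star$. It is associative, and it is a bialgebra for the coproduct dual to the product of $H$.

\emph{Generators.} The coordinate change $(x,y)\mapsto(x+s^2,y+sx+t)$ fixes $C_0$ over $\F_2[s,t]/(s^4,t^2)$. By the same argument, it preserves $I/2I$. It sends $e_{2i+3}$ to $e_{2i+3}+se_{2i+2}+te_{2i}$ to first order, and renormalizing the constant term only increases the depth. This proves (2). On words of depth one it acts by
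\begin{equation}\label{eq:Sq}
\begin{gathered}
z_n\mapsto z_n+sz_{n-1}+\cdots\quad(n=3,5,7),\qquad z_6\mapsto z_6+s^2z_4+\cdots,\\
z_9\mapsto z_9+tz_6\quad\text{if }s=0,
\end{gathered}
\end{equation}
where the omitted words have smaller weight. We have $I_2=I_4=0$, so $z_2$ and $z_4$ are nonzero in $H/2H$. By \eqref{eq:Sq}, $z_n\ne0$ in $H/2H$ for all $n\in\mathsf K$ with $n\le k$. Thus $\Lambda$ contains elements $\phi_n=c_n+(\text{higher depth})$ for $n+1\in\mathsf K$, $n<k$.

\emph{Lower bound.} Modulo $2$ we have $\tr_\Phi=\mathrm{id}$ on $C_0$, so $u'=u$. Hence $\star$ respects the filtration by depth. The coefficient $c_n$ of $\tau_uA$ is $\sum_{1\le i\le n}\binom nic_iu^{n-i}$. So, to first order in $\Phi=1+\varepsilon c_n$, the map $A\mapsto\Phi\cdot A$ changes $c_l$ by $\varepsilon\sum_{1\le i\le n}\binom ni[c_i,c_{l+n-i}]$ plus terms of higher depth. Including the right factor $\Phi(A)$, we see that $\psi\mapsto\phi_n\star\psi$ acts on $\gr\Lambda$ as $\xi_n$. Therefore $\gr\Lambda\supset\cU\cdot1$, and $\dim\cE_n\ge\dim\cU_n$ for $n\le k$.

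\emph{Upper bound.} By induction, we may assume that $\gr\Lambda\simeq\cU$ in weights less than $k$. In weights at most $k$, the terms of degree at least $2$ of the bar complex involve only those weights. So $\Tor^\Lambda_n(\F_2,\F_2)$ vanishes there for $n\ge3$, as it does for $\cU$.

Let $\Lambda'\subset\Lambda$ be the reduction of the lattice $\mathrm U\fe\cap H^\vee$. It is a sub-bialgebra, so $\Lambda$ is a free $\Lambda'$-module up to weight $k$ by \cite[Theorem 4.4]{MM}, whose proof works weight by weight. A free resolution over $\Lambda$ is then also one over $\Lambda'$. Hence $\Tor_n^{\Lambda'}(\F_2,\F_2)$, and with it $H_n(\fe)$, vanishes for $n\ge3$ in weights at most $k$. By Proposition \ref{prop:torsor}, the Hilbert series of $\cE$ is congruent modulo $T^{k+1}$ to
\[
\frac1{(1-T^4)(1-T^6)}\Bigl(1-T^2-\frac{T^3}{1-T^2}+\sum_n\dim H_2(\fe)_n\,T^n\Bigr)^{-1}.
\]
This becomes \eqref{eq:Ok} when $\dim H_2(\fe)_n$ is replaced by $2\dim S_n$. The two series agree below weight $k$, so Proposition \ref{prop:H2} gives $\dim\cE_k\le\dim\cU_k$.

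Thus equality holds in both bounds. This proves (1) and parts (1) and (3) of Theorem \ref{thm:main}. By the last assertion of Proposition \ref{prop:U}, the words with entries in $\mathsf K$ span $H/2H$. Nakayama's lemma now gives part (2).
\end{proof}

\section{Integrality of the relations}\label{sec:int}

The assertion $(\mathrm{Int}_0)$ is empty. By Proposition \ref{prop:Lambda}, the following statement completes the proof of Theorem \ref{thm:main}.

\begin{thm}\label{thm:int}
$(\mathrm{Int}_{k-1})$ implies $(\mathrm{Int}_k)$.
\end{thm}

Throughout this section, we assume that $(\mathrm{Int}_{k-1})$ holds and that $\kappa(i)\notin\cO$ for some $i\in I_k$.

\subsection{The obstruction cocycle}
Let $e\ge1$ be minimal with $2^e\kappa(i)\in\cO_{\le k-1}$, and let
\[
F=\sum_{v\in\mathcal B}m_v(a)\,v\ne0\qquad(m_v\in\F_2[a])
\]
be its reduction modulo $2$. Evaluation at the identity morphism shows that $m_1=0$. As a function, $2^e\kappa(i)$ equals $2^ei$. All words of weight less than $k$ lie in $\cO$. Hence $F$ is invariant under $\iota$ and under coordinate changes, and \eqref{eq:coprod} gives
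\begin{equation}\label{eq:cocycle}
F_v=m_v(a')\qquad(v\ne1).
\end{equation}
Here, by \eqref{eq:Velu},
\begin{equation}\label{eq:Velu2}
a_4'=a_4+a_1^2z_2,\qquad a_6'=a_6+(a_1^4+a_1a_3)z_2\qquad\text{modulo }2.
\end{equation}
Write $F=a_1^\delta F'$ with $F'$ not divisible by $a_1$. Since $a_1$ is invariant modulo $2$, the element $F'$ has all the properties just listed.

\begin{lem}\label{lem:ss}
On the curve $C_1\colon y^2+y=x^3$ over $\F_2$, we have $F'=z_2$ or $F'=z_2^2$.
\end{lem}

\begin{proof}
Over $\overline\F_2$, all cubics with $a_1=0$ and $a_3\ne0$ are obtained from $C_1$ by scaling and a coordinate change. So $F'\ne0$ on $C_1$. By homogeneity, the weights of the elements of $\mathcal B$ occurring in it are congruent modulo $3$. By \eqref{eq:cocycle} and \eqref{eq:Velu2}, $F'_v$ is constant on $X_{C_1}$ for $v\ne1$. Therefore the top term of $F'$ annihilates $\Lambda_+\star\Lambda_+$. By Proposition \ref{prop:Lambda}(1), it equals $z_n$ for some $n\in\mathsf K$, and $F'-z_n$ has filtration at most $n-3$.

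The curve $C_1$ has the automorphisms $(x,y)\mapsto(x+s^2,y+sx+t)$ with $(s,t)=(0,1)$ and with $s=1$, $t^2+t=1$. They fix $F'$. By \eqref{eq:Sq}, the first excludes $n=9$ and the second excludes $n=3,5,6,7$. Finally, $z_4\equiv z_2^2$ modulo $2$.
\end{proof}

\begin{lem}\label{lem:margin}
Let $f$ be the filtration of $F$. Then either $f\le9$, or there is an odd integer $j$ with $f+2\le j<k$.
\end{lem}

\begin{proof}
By homogeneity, $F$ vanishes on $C_0$. Every cubic over $\overline\F_2$ with $a_1=a_3=0$ arises from $C_0$ by a coordinate change. So each $m_v$ lies in the ideal $(a_1,a_3)$. Since $m_v$ has weight $k-|v|$, its degree in $a_4,a_6$ is at most $(k-|v|-1)/4$.

Suppose that $f\ge10$. The algebra $\Lambda$ is generated in the weights $\mathsf K$. So there is $v$ with $|v|\in\mathsf K$ such that $F_v$ has filtration $f-|v|$. By \eqref{eq:cocycle} and \eqref{eq:Velu2},
\[
f\le|v|+2\lfloor(k-|v|-1)/4\rfloor.
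\]
For $k\le13$ the right side is at most $9$. Hence $k\ge14$ and $f\le(k+8)/2$. The largest odd integer $j<k$ then satisfies $f+2\le j$.
\end{proof}

\subsection{Lifting the cocycle to depth one}
We first describe $\tilde\cQ$ integrally. Let $\cQ_0$ be the $\Z_{(2)}[a]$-span of those coefficients of $\Psi(1+c_1x+c_3x^2+c_5x^3)$ that have weight less than $k$, where $c_1,c_3,c_5$ now commute. By (M1), this series is $\exp\Psi_1(\log(1+c_1x+c_3x^2+c_5x^3))$. So $\cQ_0\subset\tilde\cQ\cap\cO$.

Pairing with these coefficients is the projection $\cW\to\F_2[c_1,c_3,c_5]$. It preserves depth, and it induces the quotient map $\cU\to\cU/J$ on $\gr\Lambda$. Hence the coefficients are linearly independent in $H/2H$, and the annihilator $J_\Lambda\subset\Lambda$ of their span satisfies $\gr J_\Lambda=J$. It follows that they form part of a basis of $\cO_{\le k-1}$ adapted to the filtration. By counting, they also form a basis of $\tilde\cQ$ in filtration less than $k$.

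From now on we restrict to the family \eqref{eq:level3}. Let $\Omega$ be the localization of $R_3$ at the prime $(2,a_1)$, and put $\cO_\Omega\coloneqq H_{\le k-1}\otimes\Omega$.

\begin{lem}\label{lem:lift}
There is a direct summand $N$ of $\cO_\Omega$, contained in $\tilde\cP\otimes\Omega$, such that $F'\in N/2N$. It contains whichever of $z_2,z_2^2$ occurs in Lemma \ref{lem:ss}.
\end{lem}

\begin{proof}
If $f\le9$, put $j\coloneqq f$. Otherwise take $j$ from Lemma \ref{lem:margin}. Put $m\coloneqq\mu_{j-1}$, which is $0$ in the first case. Choose elements of $J_\Lambda$ whose lowest terms are the $m$ elements $\xi_3^i\xi_5^lh$ of weight $j-1$. Lift them to linear forms $\ell_1,\dots,\ell_m\colon H_{j-1}\to\Z_{(2)}$ which vanish on $\cQ_{j-1}$. For odd $j$, define $\mathsf d\colon H_j\to H_{j-1}$ by $\iota v=-v+a_1\mathsf dv+\cdots$. Modulo $2$, $\iota$ is the coordinate change $y\mapsto y+a_1x+a_3$. So $\mathsf d$ is dual modulo $2$ to the first operator of Proposition \ref{prop:Lambda}(2).

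Let $N$ consist of the elements $p=\sum_{n\le j}p^{(n)}$, with $p^{(n)}\in H_n\otimes\Omega$, such that
\begin{equation}\label{eq:system}
p_v\in\cQ_0\ \ (v\ne1),\qquad\iota p+p\in\cQ_0,\qquad\ell_r(\mathsf dp^{(j)})=\ell_r(p^{(j-1)})=0\ \ (1\le r\le m).
\end{equation}
This is the kernel of a map $\Xi$ between finite free $\Omega$-modules.

Consider $\Xi$ over the fraction field. By \eqref{eq:Peq}, every $p\in\tilde\cP$ of filtration at most $j$ satisfies the first two conditions. The second of these gives $2\ell_r(p^{(j-1)})+a_1\ell_r(\mathsf dp^{(j)})=0$. So the last $2m$ equations impose at most $m$ conditions. The kernel therefore meets $\tilde\cP$ in dimension at least $\dim\cP_{\le j}-m$.

Now consider $\Xi$ over the residue field $\F_2(a_3)$. Let $\bar p$ be the top term of a solution of filtration $n$. The first condition shows that $\bar p$ annihilates $J_\Lambda\star\Lambda_+$. Here $\iota$ is the coordinate change $y\mapsto y+a_3$. So the second condition shows that $\bar p$ annihilates the image of $J_\Lambda$ under the second operator of Proposition \ref{prop:Lambda}(2). For $n=j$ and $n=j-1$, the last equations also apply to $\bar p$. Passing to $\gr\Lambda$ and using Lemma \ref{lem:count}, we bound the dimension of the space of top terms by
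\[
\begin{cases}
\dim\cP_n+\mu_n&n\text{ even},\ n\ne j-1,\\
\dim\cP_n&n\text{ even},\ n=j-1,\\
\dim\cP_n-\mu_{n-3}&n\text{ odd},\ n\ne j,\\
\dim\cP_n-\mu_{n-3}-m&n\text{ odd},\ n=j.
\end{cases}
\]
The sum over $n\le j$ is $\dim\cP_{\le j}-m$.

The dimension of a kernel cannot drop under specialization, so both estimates are equalities. Hence $N\subset\tilde\cP\otimes\Omega$, and $\Xi$ has the same rank over the two fields. Its cokernel is therefore free. Thus $N$ is a direct summand, and $N/2N$ is the kernel of $\Xi$ modulo $2$.

The element $F'$ satisfies \eqref{eq:system} modulo $2$. Indeed, the first condition follows from \eqref{eq:cocycle} and \eqref{eq:Velu2}, and the second from $\iota F'=F'$. The third holds because $f\le j-2$ whenever $m\ne0$. The element $z_2$ or $z_2^2$ of Lemma \ref{lem:ss} lies in $\cQ_0$ and has filtration at most $f$, so it satisfies \eqref{eq:system} as well.
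\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:int}]
Put $\cR_\Omega\coloneqq\cR\otimes_{R_3}\Omega$. By Proposition \ref{prop:Theta}, $\Theta(N)\subset\cR_\Omega$. Lift $F'$ to $p\in N$. Then $a_1^\delta p-2^e\kappa(i)\in2\cO_\Omega$, and $2^e\kappa(i)$ is the function $2^ei$ with $e\ge1$. So $a_1^\delta p/2$ agrees with an $\Omega$-linear combination of words. Applying Proposition \ref{prop:Theta} again, we get $a_1^\delta\Theta(p)\in2\cR_\Omega$. Since $a_1$ has $q$-expansion $1$ modulo $2$, we conclude that $\Theta(p)\in2\cR_\Omega$.

By Lemma \ref{lem:ss} and homogeneity, $p\equiv a_3^lz$ modulo $(2,a_1)\cO_\Omega$ for some $l\ge0$, where $z$ is $z_2$ or $z_2^2$. Both sides lie in the direct summand $N$, so the congruence holds modulo $(2,a_1)N$. Hence $\Theta(z)\in(2,a_1)\cR_\Omega$. Clearing denominators and taking a homogeneous component, we find that $a_3^{l'}\Theta(z)\in(2,a_1)\cR$ for some $l'$. Thus $\Theta(z)$ vanishes at every supersingular point, contrary to Lemma \ref{lem:detect}.
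\end{proof}

\section{Further questions}\label{sec:questions}

The following problems are not settled here.
\begin{itemize}
\item \textbf{Smaller entries.} Okounkov also conjectured that the entries $2,3,4,5$ suffice to span. Removing $6,7,9$ from Theorem \ref{thm:main}(2) would require the terms of higher depth of the elements $\phi_n$.
\item \textbf{The Schlesinger--Zudilin model.} For the span of all $q$MZVs, Bachmann and K\"uhn \cite{BKdim} predict the Hilbert series $1/(1-T-T^2-T^3+T^6+T^7+T^8+T^9)$. It is natural to try to extend our argument by allowing simple poles in $\Gr_C$.
\item \textbf{Confluence relations.} To prove that the relations of \cite{Hirose} give all relations among Okounkov's $q$MZVs, it now suffices to derive from them the upper bound \eqref{eq:Ok}.
\end{itemize}

\appendix
\section{Proofs of some technical statements}\label{app}

\subsection{Proof of Lemma \ref{lem:jump}}\label{app:jump}
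Let $F=G_{k_1,\dots,k_d}$ with $k_1\ge3$. For $0\le s\le1$, replace each factor $\lambda^{-k_i}$ by $\lambda^{-k_i}|\lambda|^{-s}$. All estimates below are uniform in $s$ and $\nu$. For either order attached to $\nu$, the points $\lambda_2,\dots,\lambda_d$ lie in a strip through $0$ of width at most $|\lambda_1|$. Over the nonzero lattice points of such a strip,
\begin{equation}\label{eq:strip}
\sum|\lambda|^{-2}\ll\log(2+|\lambda_1|),\qquad\sum|\lambda|^{-3/2}\ll|\lambda_1|^{1/2}.
\end{equation}
So the sums converge absolutely and are continuous in $s$.

For $s>0$, the sum over all tuples of nonzero lattice points converges absolutely. As the positive half-plane rotates, each tuple enters and leaves the range of summation at most once, and it does so at a primitive direction. The two identities of the lemma therefore hold for $s>0$. By dominated convergence, it remains to prove the bound on $j_\nu$ uniformly in $s$.

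Group the variables into blocks lying in the same row $\mu+\Z\nu$, where $\mu$ is a shortest vector of the row. Then $|\mu+n\nu|\asymp|\mu|+|n\nu|$. The two orders differ only inside the rows. Consider a block in a row with $\mu\ne0$. Put $\varkappa=3$ for the first block and $\varkappa=2$ otherwise. The sum over the block is $O(\sum_{\lambda\in\mu+\Z\nu}|\lambda|^{-\varkappa})$. We claim that reversing the row changes it by
\begin{equation}\label{eq:block}
O(|\nu|^{-5/2}|\mu|^{1/2-\varkappa}).
\end{equation}

A block with one variable does not change, so assume that there are at least two. If $|\mu|\ge|\nu|/4$, the block sum itself is $O(|\mu|^{-\varkappa}|\nu|^{-2})$, which suffices. Let $|\mu|<|\nu|/4$. It is enough to obtain $O(|\mu|^{1-\varkappa}|\nu|^{-3})$. The terms with at least two variables different from $\mu$ satisfy this bound. The other terms occur only in blocks with two variables. Their change is a sum of two expressions
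\[
\pm g(\mu)\sum_{n>0}\bigl(g'(\mu+n\nu)-g'(\mu-n\nu)\bigr),
\]
where $g,g'$ are the two factors. The inner sum is $O(|\nu|^{-3})$ if $g'$ has exponent at least $3$. If the exponent is $2$, then $g'$ is even and the inner sum is $O(|\mu||\nu|^{-3})$. This proves \eqref{eq:block}.

A block in the row $\mu=0$ changes only if its weight is odd, and then by $O(|\nu|^{-3})$. Reversing the blocks one at a time and using \eqref{eq:strip}, we obtain
\[
j_\nu\ll|\nu|^{-5/2}\sum_{\lambda\ne0}|\lambda|^{-5/2}\log^d(2+|\lambda|)\ll|\nu|^{-5/2}.
\]
This completes the proof.\qed

\subsection{Proof of Lemma \ref{lem:eps}}\label{app:eps}
Identify $\Gr_{C_0}$ with the group $1+u^{-2}\fm[u^{-1}]$, and put $\check A(u)\coloneqq A(-u)^{-1}$. Consider the group of all series $g$ over $\C$ with $g\cdot\Gr_{C_0}\subset\Gr_{C_0}$. The factorization which defines $g\cdot A$ is unique and commutes with translations. So there is a unique series $g^-$ with
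\[
(g\cdot A)(u)=g(\tau_uA)\,A(u)\,g^-(\tau_uA).
\]
Put $(\epsilon g)(A)\coloneqq g^-(\check A)^{-1}$. Then $\epsilon g\cdot A=(g\cdot\check A)\check{\ }$. Since $(g'\circ g)^-(A)=g^-(A)\,g'^-(g\cdot A)$, the map $\epsilon$ is a graded automorphism of this group.

For $g=e^{tb_2}$ we have $g^-=e^{-tb_2}$, and $b_2(\check A)=-b_2(A)$. Hence $\epsilon g=g^{-1}$.

Now let $g=\rho_\nu$ and $A'=g\cdot A$. Put $Z_\nu^-(A)\coloneqq\prod_{n<0}A(n\nu)=Z_\nu(\check A)^{-1}$. The element $A'$ is characterized by $\prod_{n\in\Z}A'(u+n\nu)=\prod_{n\in\Z}A(u-n\nu)$. It follows that $A\mapsto A'$ commutes with $A\mapsto\check A$, and that
\[
g(A)=Z_\nu(A')^{-1}Z_{-\nu}(A),\qquad g^-(A)=Z^-_{-\nu}(A)Z_\nu^-(A')^{-1}.
\]
Therefore $\epsilon g=g$, and $\epsilon$ fixes every $\sigma_k$.\qed

\subsection{Proof of Lemma \ref{lem:twist}}\label{app:twist}
Write $2F^-=\text{const}+\sum f(m,n)q^{mn}$ with $f$ symmetric. The series $F^\chi$ differs from a subseries of $F$ by
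\begin{equation}\label{eq:minus}
\sum_{\chi(m)=\chi(n)=-1}f(m,n)q^{mn}.
\end{equation}
Fix $r\ge0$ and put $g(m,n)\coloneqq\sum_{i=0}^rf(2^im,2^{r-i}n)$. This is a symmetric polynomial. By hypothesis, $\sum_{mn=N}g(m,n)$ is integral for every odd $N$.

Take $N=1,\ell,\ell\ell',\ell^2$ in turn, for distinct odd primes $\ell,\ell'$. We find that $g(1,1)$, $2g(1,\ell)$, $2g(\ell,\ell')$ and $g(\ell,\ell)$ are integral. The primes are dense in $\Z_2^\times$. So $2g(m,n)$ and $g(m,m)$ are integral for all odd $m,n$. Since $\chi(2)=1$, the coefficient of $q^{2^rN}$ in \eqref{eq:minus} is a sum of such numbers.\qed

\subsection{Proof of Proposition \ref{prop:U}}\label{app:U}
For $w\in\{1,2,4,8\}$ we have $\partial_w=0$, so $\xi_w$ is left multiplication by $c_w$. For distinct $i,j\in\{1,2,4\}$ we have
\[
\partial_{i+j}c_l=[c_i,c_{l+j}]+[c_j,c_{l+i}].
\]
The commutator of $\xi_n$ with left multiplication by $f$ is left multiplication by $[c_n,f]+\partial_nf$. The eight relations follow from this. In particular $[\xi_6,\xi_1]$ is left multiplication by $\varpi\coloneqq[c_6,c_1]+[c_5,c_2]+[c_3,c_4]$.

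Let $\cU'$ be the algebra defined by these relations. Order the generators so that $\xi_3>\xi_5>\xi_6$ come before the rest. The leading words of the relations are the $\xi_n\xi_w$ with $n\in\{3,5,6\}$, $w\in\{1,2,4\}$ and $(n,w)\ne(6,1)$. They have no overlaps. By \cite{Anick}, $\cU'$ has global dimension $2$, and the reciprocal of its Hilbert series is
\begin{equation}\label{eq:factor}
(1-T^4-T^6-T^7)(1-T^2-T^3-T^5)-2T^9.
\end{equation}
This is the denominator of \eqref{eq:Ok}. It remains to find this many independent elements in $\cU\cdot1$.

Let $Y$ be the span of $c_1,c_2,c_4,c_8$, and let $B$ be the free algebra on the other letters. Grade $\cW$ by the number of letters from $Y$. Identify $b\otimes y\in B\otimes Y$ with $\ad(b)y$. Lazard elimination gives $\cW=\mathrm T(B\otimes Y)\otimes B$, where $\mathrm T$ is the tensor algebra. The operators $\xi_n$ with $n=i+j\in\{3,5,6\}$ do not lower the degree. Modulo higher degree, $\xi_n$ acts on $B$ as left multiplication by $c_n$, and $\ad c_n+\partial_n$ acts on $B\otimes Y$ as
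\[
\Xi_n(b\otimes c_w)=c_nb\otimes c_w+bc_{w+j}\otimes c_i+bc_{w+i}\otimes c_j.
\]
Here the second term is omitted if $w=j$, and the third if $w=i$.

Define $\pi_1,\pi_2\colon B\otimes Y\to B$ as follows. The map $\pi_1$ takes the coefficient of $c_8$. The map $\pi_2$ sends $bc_{7-w}\otimes c_w$ to $b$ for $w=1,2,4$, and kills all other monomials. Then $\pi_1\Xi_n=c_n\pi_1$. The last two terms of $\Xi_n(b\otimes c_w)$ survive under $\pi_2$ only when $i+j+w=7$, and then they cancel. So $\pi_2\Xi_n=c_n\pi_2$ on the invariant subspace $B_+\otimes Y+B\otimes c_8$.

The pair $(\pi_1,\pi_2)$ sends $c_8$ to $(1,0)$ and $\varpi$ to $(0,1)$. Hence $c_1,c_2,c_4$ and the images of $c_8$ and $\varpi$ under all monomials in $\Xi_3,\Xi_5,\Xi_6$ are linearly independent. Their span $Y'\subset B\otimes Y$ has Hilbert series
\[
T^2+T^3+T^5+\frac{2T^9}{1-T^4-T^6-T^7}.
\]
Each element of $Y'$ is the lowest term of some $f$ such that left multiplication by $f$ belongs to $\cU$. So the lowest terms of the elements of $\cU\cdot1$ include $\mathrm T(Y')\otimes\F_2\langle c_3,c_5,c_6\rangle$. The Hilbert series of this space is the reciprocal of \eqref{eq:factor}. Thus $\cU'\to\cU\to\cU\cdot1$ are isomorphisms.

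Finally, setting $b_k=0$ for $k\notin\mathsf K$ respects the grading and commutes with $\pi_1$ and $\pi_2$. So the same lowest terms remain independent, which proves the last assertion.\qed

\end{document}
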